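\documentclass[11pt]{article}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CK}{\omega_1^{\mathrm{CK}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\title{Polynomial Flows with Birkhoff Centres of Transfinite Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the depth of the Birkhoff centre of a flow, the number of times one must pass to the nonwandering set before the process stops. Birkhoff asked how large the depth can be in dimension three. Maier showed that no countable ordinal bounds it, and Shilnikov gave $C^\infty$ examples. We settle the question for real-analytic flows, and in fact for polynomial vector fields of a fixed degree. We construct a one-parameter polynomial family on the unit ball of $\R^3$ whose depth, at all but countably many parameters $\mu$ in an interval, is exactly the least ordinal not computable from $\mu$. In particular the depth exceeds any given countable ordinal for suitable $\mu$. One member of the family has rational coefficients and its depth is the Church--Kleene ordinal, the largest value possible for such a field. It follows that every closed analytic manifold of dimension at least three carries analytic flows and diffeomorphisms of arbitrarily large countable depth. The proof replaces the cutoff functions of smooth dynamics by a reversible computation that the flow carries out without error.
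\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and overview}

A point is nonwandering for a flow if there are orbits that start arbitrarily close to it and later come back arbitrarily close to it. The returning orbits may themselves be wandering. So if we restrict the flow to its nonwandering set $\Omega_1$, the new nonwandering set $\Omega_2$ can be strictly smaller. Birkhoff \cite{Bir26,Bir27} iterated this operation transfinitely and showed that, on a compact space, the sequence
\[
\Omega_1\supset\Omega_2\supset\cdots\supset\Omega_\omega\supset\Omega_{\omega+1}\supset\cdots
\]
stops at a countable ordinal. Its final term, the \emph{centre}, is the closure of the set of recurrent points. The ordinal at which it stops is the \emph{depth} of the centre.

Birkhoff asked whether the depth can exceed three for a flow on a closed three-dimensional phase space \cite{Bir29}. Maier \cite{Mai50} showed that it can exceed any given countable ordinal, and Shilnikov \cite{Shi69} achieved this with $C^\infty$ equations in $\R^3$. On closed surfaces the depth is at most three \cite{ST70,Neu76}. For analytic equations, the classical setting of Birkhoff's theory, the question has to our knowledge remained open. We know of no earlier analytic flow of infinite depth.

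Smoothness helps because a smooth flow can be stopped on any closed set: one multiplies the vector field by a function that vanishes exactly there. This turns a complicated closed set into complicated dynamics, for instance through the following kind of system.

\begin{definition}[informal; see Definition \ref{def:realize}]
Let $\rho$ be irrational and let $O\subset(0,1)^2$ be open. The \textbf{stopped rotation} $(\rho,O)$ is the partially defined map that sends $(\xi,\eta)\in O$ to $(\xi+\rho \bmod 1,\eta)$. A flow \textbf{realizes} it if this map is the first-return map of the flow to a square transversal.
\end{definition}

\noindent Suitable sets $O$ force any depth one likes (Section \ref{sec:example}). The zero set of an analytic function is far too tame to cut out such sets, and a polynomial has only finitely many coefficients in which to describe them. We therefore do not stop orbits. Each orbit leaving the transversal runs a program that searches for a proof that $(\xi,\eta)\in O$. If it finds one, it undoes its work and returns. Otherwise it searches forever.

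The difficulty is that the real numbers $\xi$ and $\eta$ must survive an arbitrarily long computation with no error at all. We achieve this by storing them in multivalued first integrals of the vector field.

\subsection{Our results}

For a real number $\mu$, let $\omega_1^\mu$ be the least ordinal that is not the order type of a well-ordering computable from $\mu$. It is countable. For computable $\mu$ it is the Church--Kleene ordinal $\CK$. Write $D$ for the closed unit ball of $\R^3$.

\subsubsection{Transfinite depth: existence and sharpness}

\begin{theorem}\label{thm:main}
There are an open interval $J\ni1$ and a family $X_\mu$ of vector fields on $\R^3$, vanishing on $\partial D$, with the following properties. The components of $X_\mu$ are polynomials with rational coefficients in $\mu$ and the three coordinates. For every $\mu\in J\setminus\sqrt2\,\Q$, the centre of the flow of $X_\mu$ on $D$ has depth exactly $\omega_1^\mu$.
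\end{theorem}

\noindent The upper bound holds for every polynomial field whose coefficients are computable from $\mu$ (Proposition \ref{prop:upper}). So the family is as deep as its coefficients allow.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item There is an integer $d$ such that, for every countable ordinal $\alpha$, some polynomial vector field of degree at most $d$ defines a flow on $D$ of depth greater than $\alpha$.
\item Some polynomial vector field with rational coefficients defines a flow on $D$ of depth $\CK$. No flow on a closed unit ball, of any dimension, defined by a polynomial field with rational coefficients has greater depth.
\end{enumerate}
\end{corollary}

\noindent The examples can be transplanted to any closed manifold, which answers Birkhoff's question in the analytic category.

\begin{theorem}\label{thm:manifolds}
Let $M$ be a closed real-analytic manifold of dimension at least three, and let $\alpha$ be a countable ordinal. There is a real-analytic flow on $M$ such that both the flow and its time-one map have depth greater than $\alpha$.
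\end{theorem}

\noindent For flows, the bound on surfaces quoted above shows that dimension three is optimal.

\subsubsection{Exact return maps}

All of the lower bounds come from one realization theorem. Consider an algorithm that, with a real number $\rho$ as oracle, lists open rectangles with rational corners in $(0,1)^2$. Let $O^\rho$ be the union of the listed rectangles.

\begin{theorem}\label{thm:realization}
For every such algorithm there are an open interval $J\ni1$ and a family $X_\mu$ of vector fields on $\R^3$, polynomial over $\Q$ in $\mu$ and the coordinates and vanishing on $\partial D$, with the following property. Whenever $\mu\in J$ and $\rho=\mu/\sqrt2$ is irrational, the flow of $X_\mu$ on $D$ realizes the stopped rotation $(\rho,O^\rho)$.
\end{theorem}

\noindent The proof has three steps. We first write a reversible program with two real registers, whose only operations are adding $\pm1$ or $\pm\rho$ to a register and comparing a register with $1$. We then model the program by a smooth flow, in which a comparison is a line of saddles and an addition is a loop around a vertical axis. Finally we approximate by polynomials the two \emph{first integrals} of this flow, keeping their monodromy and their critical values fixed. The resulting polynomial field is smoothly orbit equivalent to the model on the region that matters.

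\section{Related work}

\paragraph{Depth of the centre.} Besides the work of Maier and Shilnikov, see Neumann \cite{Neu78} for flows, and Akin and Glasner \cite{AG} and Akin \cite{Aki26} for homeomorphisms of compact metric spaces. The construction in \cite{Aki26} realizes each countable ordinal as a depth. Building a system of large depth from a well-founded tree is a familiar device, as is stopping an irrational linear flow. We claim no novelty for the idea behind Section \ref{sec:example}. Our contribution is to produce such behaviour with a polynomial vector field.

\paragraph{Computation in flows.} Moore \cite{Moo91} embedded Turing machines in smooth maps and flows, and Cardona, Miranda, Peralta-Salas and Presas \cite{CMPP} embedded them in three-dimensional Euler flows. Polynomial simulations in higher dimensions appear in \cite{GCB,CMP}. Korda \cite{Kor26} recently proved that Lyapunov stability of polynomial vector fields is undecidable. The usual way to make a polynomial simulation reliable, as in \cite{GCB}, is to contract the state towards a discrete set of codes. That would destroy the real data $(\xi,\eta)$, which we must preserve.

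We also need the simulation to be correct on open regions, since we must exclude recurrent points from an open set. The requirement that configurations be represented by regions with nonempty interior is that of Cotler and Rezchikov \cite{CR24}, whose universal example is $C^\infty$.

\paragraph{Reversible computation.} Orbits of a flow cannot merge, so our programs must be reversible. Recording a history and then erasing it by running backwards is due to Lecerf \cite{Lec63} and Bennett \cite{Ben73}. Packing many counters into two is due to Minsky \cite{Min67}, and Morita \cite{Mor96} did it reversibly. Our switches are controlled swaps in the sense of Fredkin and Toffoli \cite{FT82}. Section \ref{sec:network} adapts these ideas to registers that also carry an angle.

\paragraph{Perturbation with fixed holonomy.} A geometric structure is locally determined by its holonomy; this principle goes back to Ehresmann and Thurston \cite{Thu}. Lemma \ref{lem:stability} is a version of it for a transverse structure with saddle singularities. We prove it by Moser's path method \cite{Mos65}.

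\section{Preliminaries}

\subsection{The centre and its depth}

Let $\varphi$ be a continuous flow on a compact metric space $M$. If $Y\subset M$ is closed and invariant, let $\mathrm{NW}(Y)$ be the set of $p\in Y$ such that every neighbourhood $U$ of $p$ contains a point $q\in Y$ with $\varphi_t(q)\in U$ for some $t\ge1$. This set is again closed and invariant.

\begin{definition}[Centre and depth]
Put $\Omega_0(\varphi)=M$ and $\Omega_{\beta+1}(\varphi)=\mathrm{NW}(\Omega_\beta(\varphi))$, and take intersections at limit ordinals. The \textbf{depth} of $\varphi$ is the least $\delta$ with $\Omega_{\delta+1}(\varphi)=\Omega_\delta(\varphi)$, and $\Omega_\delta(\varphi)$ is the \textbf{centre}. For a homeomorphism the definitions are the same, with integer times.
\end{definition}

A point is \emph{recurrent} if it belongs to its own $\omega$-limit set. We use Birkhoff's theorem that the centre is the closure of the set of recurrent points \cite[Chapter VII]{Bir27}, \cite[Chapter V]{NS60}.

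If $f=\varphi_1$, transfinite induction shows that $\Omega_\beta(f)\subset\Omega_\beta(\varphi)$. Each $\Omega_\beta(f)$ is invariant under the flow, because every $\varphi_t$ commutes with $f$. Consequently:
\begin{equation}\label{eq:criterion}
\text{if $\Omega_\alpha(f)$ is not contained in the centre of $\varphi$, then $f$ and $\varphi$ have depth greater than $\alpha$.}
\end{equation}

\subsection{Trees and computable ordinals}

A \emph{tree} is a set of finite sequences of natural numbers that is closed under initial segments. A node $\sigma$ is \emph{well-founded} if no infinite branch passes through it. Its rank is then defined recursively by $\rk\sigma=\sup\{\rk\sigma'+1\}$, where $\sigma'$ runs over the children of $\sigma$.

`Computable from $\mu$' means computable with the oracle $\{q\in\Q:q<\mu\}$. For each $\alpha<\omega_1^\mu$ there is a tree computable from $\mu$ whose root is well-founded and has rank at least $\alpha$. One takes the strictly decreasing sequences in a $\mu$-computable well-ordering of type $\alpha$.

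We need one result from recursion theory.

\begin{theorem}[Spector \cite{Spe61}; see \cite{Sac90}]\label{thm:spector}
Let $\Gamma$ be a monotone map from subsets of $\N$ to subsets of $\N$, such that the relation $i\in\Gamma(S)$ is arithmetical in $S$ and $\mu$. Put $S_0=\emptyset$ and $S_{\beta+1}=\Gamma(S_\beta)$, and take unions at limit ordinals. Then $S_{\kappa+1}=S_\kappa$ for $\kappa=\omega_1^\mu$.
\end{theorem}

\subsection{Stopped rotations}

Given an irrational $\rho\in(0,1)$, write $\Lambda=\Z+\Z\rho$. Note that $\Lambda\cap\Q=\Z$.

\begin{definition}[Realization]\label{def:realize}
Let $O\subset(0,1)^2$ be open and let $\varphi$ be a smooth flow on a compact $n$-manifold, possibly with boundary. We say that $\varphi$ \textbf{realizes} $(\rho,O)$ if there is a hypersurface $\Sigma$, embedded in the interior and transverse to the flow, with coordinates $(\xi,\eta,w)\in(0,1)^2\times B$, such that the conditions below hold. Here $B$ is an open ball in $\R^{n-3}$ (a point if $n=3$), and a point of $\Sigma$ \emph{returns} if its orbit meets $\Sigma$ at a positive time.
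\begin{enumerate}
\item[(R1)] There is $t_*>0$ such that no point returns before time $t_*$.
\item[(R2)] If $(\xi,\eta,w)$ returns, then $(\xi,\eta)\in O$ and the first return is $(\xi+\rho\bmod1,\eta,w)$.
\item[(R3)] If $(\xi,\eta)\in O$ and $\xi,\eta\notin\Lambda$, then $(\xi,\eta,w)$ returns.
\end{enumerate}
\end{definition}

\subsection{A stopped rotation of large depth}\label{sec:example}

To each finite sequence $\sigma$ attach an interval $I_\sigma=(m_\sigma-r_\sigma,\,m_\sigma+r_\sigma)$ by
\[
m_\emptyset=r_\emptyset=\tfrac12,\qquad m_{\sigma n}=m_\sigma+2^{-n-1}r_\sigma,\qquad r_{\sigma n}=2^{-n-3}r_\sigma\qquad(n\ge0).
\]
The intervals $I_{\sigma n}$ are pairwise disjoint and lie in $I_\sigma$. As $n\to\infty$ we have $m_{\sigma n}\to m_\sigma$ and $r_{\sigma n}\to0$. Each $m_\sigma$ is a rational number in $(0,1)$, so $m_\sigma\notin\Lambda$.

Fix a computable map $\pi:\N\to\N$ that takes every value infinitely often. For a tree $T$, let $T^*$ be the tree of sequences $(n_1,\dots,n_k)$ with $(\pi(n_1),\dots,\pi(n_k))\in T$. A node of $T^*$ lying over a well-founded node of $T$ is well-founded and has the same rank. If this rank exceeds $\beta$, the node has infinitely many children of rank at least $\beta$. Define
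\begin{equation}\label{eq:OT}
O_T=\bigcup_{\sigma\in T^*}(r_\sigma,1)\times I_\sigma .
\end{equation}

\begin{proposition}\label{prop:depth}
Suppose that $\varphi$ realizes $(\rho,O_T)$ and that $T$ has a well-founded node of rank at least $\alpha$. Then $\varphi$ and $f=\varphi_1$ have depth greater than $\alpha$.
\end{proposition}

\begin{proof}
\emph{Step 1. If $\sigma\in T^*$ is well-founded, then $\Sigma_\sigma=\{\eta\in I_\sigma\}\subset\Sigma$ is disjoint from the centre of $\varphi$.}

Let $\eta\in I_\sigma$. The nodes $\sigma'\in T^*$ with $\eta\in I_{\sigma'}$ form a chain through $\sigma$, and this chain is finite. So there is $r>0$ such that $(\xi,\eta)\notin O_T$ for $0<\xi\le r$. Every forward orbit of the rotation enters $(0,r]$. By (R2), each point of $\Sigma_\sigma$ therefore returns only finitely many times.

The set $\bigcup_{|t|<1}\varphi_t(\Sigma_\sigma)$ is open by transversality. A recurrent point in it would give a point of $\Sigma_\sigma$ that returns infinitely often. So this open set misses the centre.

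\emph{Step 2. Fix $w\in B$. If $\sigma\in T^*$ is well-founded, $\rk\sigma\ge\beta$ and $\xi\in(0,1)\setminus\Lambda$, then $p=(\xi,m_\sigma,w)$ lies in $\Omega_\beta(f)$.}

We use induction on $\beta$. The cases where $\beta$ is zero or a limit are immediate. Suppose that $\rk\sigma\ge\beta+1$, so that $p\in\Omega_\beta(f)$, and let $U$ be a neighbourhood of $p$. Choose an open $U'\ni p$ and an integer $N>2$ with $\varphi_t(U')\subset U$ for $|t|\le1/N$.

Write $\xi_k=\xi+k\rho\bmod1$. Choose integers $0=k_0<k_1<\dots<k_N$, with consecutive differences at least $1/t_*$, such that $(\xi_{k_i},m_\sigma,w)\in U'$ for each $i$. Then choose a child $\sigma'=\sigma n\in T^*$ of rank at least $\beta$, with $n$ so large that
\[
r_{\sigma'}<\min_{0\le k\le k_N}\xi_k\qquad\text{and}\qquad(\xi_{k_i},m_{\sigma'},w)\in U'\quad(0\le i\le N).
\]
The point $q=(\xi,m_{\sigma'},w)$ lies in $\Omega_\beta(f)$ by induction. By \eqref{eq:OT}, (R2) and (R3), it returns at least $k_N$ times. Hence it visits $U'$ at times $t_0<\dots<t_N$, whose consecutive differences are at least $1$ by (R1).

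By the pigeonhole principle, some $t_j-t_i$ with $i<j$ is within $1/N$ of a positive integer $l$. The point $\varphi_{t_i}(q)$ lies in $U\cap\Omega_\beta(f)$, and its image under $f^l$ lies in $U$. Thus $p\in\Omega_{\beta+1}(f)$.

The two steps and \eqref{eq:criterion} prove the proposition.
\end{proof}

\subsection{Reversible charts}

A \emph{chart} is a finite collection of nodes joined by wires. A token moves through it carrying some data. There are two kinds of node.
\begin{itemize}
\item An \emph{update} has one input and one output. It applies a partial bijection to the data.
\item A \emph{switch} has inputs $0,1$, outputs $0,1$, and a predicate. A token arriving at input $i$ leaves by output $i$ if the predicate holds, and by output $1-i$ if it does not. The data are unchanged.
\end{itemize}
Each wire joins an output to an input, and each port carries at most one wire. Ports without a wire are \emph{free}. The \emph{mirror} of a chart is obtained by exchanging inputs with outputs and inverting the updates. It retraces every run of the original chart backwards.

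A \emph{counter} takes values in $\N$. It can be incremented, decremented when positive, and tested by the predicate `is zero'.

\begin{lemma}\label{lem:counters}
Let $a,b$ be counters and let $p\ge1$. There are charts using only these counters which, on tokens entering with $b=0$, respectively
\begin{enumerate}
\item[(i)] take $(a,0)$ to $(0,pa)$;
\item[(ii)] take $(a,0)$ to $(pa,0)$;
\item[(iii)] act as a switch with predicate `$p$ divides $a$'.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the token enters input $0$ of a switch $E$ with predicate $b=0$. Output $0$ of $E$ leads to input $0$ of a switch $S$ with predicate $a=0$. Output $0$ of $S$ is the exit. Output $1$ of $S$ leads, through the updates $a\mapsto a-1$ and $b\mapsto b+p$, to input $1$ of $E$. A token arriving there has $b\ne0$, so it again leaves $E$ by output $0$.

For (ii), follow (i) by the chart (i) with $p=1$ and the counters exchanged.

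For (iii), modify the loop in (i) so that it passes in turn through $p$ copies $S_0,\dots,S_{p-1}$ of $S$, each followed by $a\mapsto a-1$ and $b\mapsto b+1$. This chart takes $(a,0)$ to $(0,a)$, and the token exits at $S_r$ with $r\equiv a\pmod p$. Take two copies of it, for the inputs $i=0,1$, and two copies of its mirror, for the outputs $j=0,1$. Wire exit $r$ of copy $i$ to entrance $r$ of mirror $j$, where $j=i$ if $r=0$ and $j=1-i$ otherwise. Each entrance receives exactly one wire, and the mirror restores $(a,0)$.
\end{proof}

\section{Polynomial flows of transfinite depth}

We prove Theorem \ref{thm:realization} in Sections \ref{sec:network}--\ref{sec:polynomial}. We then bound the depth from above and deduce the remaining results.

\subsection{A reversible network for a stopped rotation}\label{sec:network}

\begin{definition}[Network]
A \textbf{network} is a chart whose data are two real \emph{registers} $(s_1,s_2)$. Its updates add $\pm1$ or $\pm\rho$ to a register, and its predicates are $s_1<1$ and $s_2<1$. A token is \emph{stuck}, and moves no further, if it reaches a switch whose tested register equals $1$.
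\end{definition}

\noindent The description of a network does not depend on the value of $\rho$.

\begin{proposition}\label{prop:network}
For every algorithm as in Theorem \ref{thm:realization} there is a network with no free ports, and a marked input of one of its switches, with the following properties. Let $\rho\in(0,1)$ be irrational, let $\xi,\eta\in(0,1)$, and start a token at the marked input with registers $(1+\xi,\eta)$.
\begin{enumerate}
\item[(a)] Both registers are positive at every switch that the token visits.
\item[(b)] If the token comes back to the marked input, then $(\xi,\eta)\in O^\rho$, and on its first return the registers are $(1+\xi',\eta)$ with $\xi'=\xi+\rho\bmod1\in(0,1)$.
\item[(c)] If $(\xi,\eta)\in O^\rho$ and $\xi,\eta\notin\Lambda$, then the token comes back.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with a more generous kind of data: finitely many counters, and two \emph{angles} $\xi,\eta\in(0,1)$. An angle can be rotated by $\pm\rho$ modulo $1$, and tested by the predicate `is less than $\rho$'. The token is stuck if a rotation would produce $0$ or if a tested angle equals $\rho$. This never happens when $\xi,\eta\notin\Lambda$.

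\emph{Step 1. An ordinary program.} For the moment also allow \emph{merges}, which are nodes with two inputs and one output. Charts with merges are ordinary counter machines, and can run any algorithm \cite{Min67}.

By rotating and testing, such a machine learns for $k=1,2,\dots$ whether $\xi+k\rho\bmod1$ is less than $\rho$. This happens exactly when $\lfloor\xi+k\rho\rfloor$ exceeds $\lfloor\xi+(k-1)\rho\rfloor$. So the machine can compute $N_k=\lfloor\xi+k\rho\rfloor$, unless it gets stuck. We have
\[
|N_k/k-\rho|<1/k,\qquad N_k-k\rho<\xi<N_k+1-k\rho .
\]
The first inequality computes $\rho$ to any precision. As $\rho$ is irrational, this answers all oracle queries. Since the numbers $\xi+k\rho\bmod 1$ are dense, the second pair of inequalities yields arbitrarily short rational intervals containing $\xi$. The same applies to $\eta$.

Let the machine list the rectangles of $O^\rho$ while refining its estimates of $\xi$ and $\eta$. It halts, at a single exit, once it has verified that the initial pair $(\xi,\eta)$ lies in a listed rectangle. Started with all counters zero, it halts only if $(\xi,\eta)\in O^\rho$. It does halt if in addition $\xi,\eta\notin\Lambda$. In all other cases it runs forever or gets stuck.

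\emph{Step 2. Removing merges.} Add a history counter $h$ and a scratch counter, both initially zero. Replace each merge as follows. On its $i$-th input perform $h\mapsto2h+i$, and feed the result to input $i$ of a switch with predicate `$2$ divides $h$'. In both cases the token leaves by output $0$, which we use as the output of the merge. Lemma \ref{lem:counters} supplies these operations. We obtain a chart $A$ without merges that halts on the same inputs.

Now form a loop consisting of $A$, the mirror of $A$, and the update $\xi\mapsto\xi+\rho\bmod1$, and return to the entrance of $A$. If $A$ halts, its mirror resets all counters to zero and restores both angles. So a completed circuit changes nothing except for the final rotation.

\emph{Step 3. Two registers.} Let the counters be $n_1,\dots,n_k$ and let $p_1,\dots,p_k$ be distinct primes. Represent the data by
\[
s_1=p_1^{n_1}\cdots p_k^{n_k}+\xi,\qquad s_2=\eta .
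\]
A network can use $a=\lfloor s_1\rfloor$ and $b=\lfloor s_2\rfloor$ as counters without changing the fractional parts. By Lemma \ref{lem:counters} it can increment $n_i$ (multiply $a$ by $p_i$), decrement $n_i$ (use the mirror), and switch on $n_i=0$ (test divisibility by $p_i$ and exchange the outputs).

Next consider a register $s$ whose integer part is zero. To test whether $s<\rho$, add $1-\rho$ on both inputs of a switch with predicate $s<1$, and add $\rho-1$ on both outputs. To rotate $s$ by $\rho$, add $\rho$ and enter input $0$ of a switch with predicate $s<1$. Then use a second such switch:
\begin{itemize}
\item From output $0$ of the first, add $1-\rho$ and go to input $1$ of the second. Here $s>1$.
\item From output $1$ of the first, add $-\rho$ and go to input $0$ of the second. Here $s<1$.
\end{itemize}
Either way the token leaves the second switch by output $0$, and we add $\rho-1$. The net effect is rotation by $\rho$, and the mirror rotates by $-\rho$. These charts get stuck exactly when the operations they implement do.

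This handles $\eta$. To operate on $\xi$, first move $a$ into $b$ by Lemma \ref{lem:counters}(i) with $p=1$, and afterwards move it back by the mirror. For a test, do this on each input and each output. At every switch the registers are positive.

Finally, insert at the entrance of $A$ a switch with predicate $s_2<1$, using its input $0$ and output $0$, and mark this input. The token passes it only between circuits, when all $n_i$ vanish and $s_1=1+\xi$. There are as many free inputs as free outputs. Wire them together arbitrarily; our tokens never reach them.
\end{proof}

From now on we combine consecutive updates. The network then consists of switches and of wires between them. Each wire carries a label $(\lambda_1,\lambda_2)$ that is added to $(s_1,s_2)$, where
\[
\lambda_j=k_j+l_j\rho,\qquad k_j,l_j\in\Z .
\]
A switch has \emph{type} $j$ if it tests $s_j$.

\subsection{A smooth model of the network}\label{sec:model}

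We represent the registers by $x_j=e^{2\pi(1-s_j)}$. Then $s_j<1$ means $x_j>1$, and positive registers give $0<x_j<e^{2\pi}<1000$. Let $Q=[-1,1000]^2$.

\paragraph{Blocks.} For each switch take a copy of the \emph{block}
\[
\{(a,b,c)\in\R^3:\ |a|\le32,\ |b|\le32,\ (1+ab,\,c)\in Q\}.
\]
If the switch has type $j$, define on its block
\[
x_j=1+ab,\qquad x_{3-j}=c,\qquad V=a\,\partial_a-b\,\partial_b .
\]
The faces $b=32$ and $b=-32$ are the inputs $0$ and $1$. The faces $a=32$ and $a=-32$ are the outputs $0$ and $1$. These four faces are disjoint because $|ab|<32^2$ on the block, and $(x_1,x_2)$ maps each of them diffeomorphically onto $Q$.

The functions $x_1,x_2$ are constant along $V$. An orbit entering by input $i$ leaves by output $i$ if $ab>0$, and by output $1-i$ if $ab<0$. If $ab=0$ it converges to the \emph{axis} $a=b=0$. This is exactly the rule of the switch.

\paragraph{Tubes.} For each wire take a \emph{tube} $Q\times[0,1]$ with coordinates $(x_1,x_2,\tau)$. Glue $\tau=0$ to the output face where the wire begins, and $\tau=1$ to the input face where it ends, matching $(x_1,x_2)$. The smooth structure is fixed by extending $\tau$ into the blocks, as $\log(|a|/32)$ near an output and as $1-\log(|b|/32)$ near an input. In these coordinates $V=\partial_\tau$ near each face.

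Fix a smooth nondecreasing function $\chi$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. On a tube with label $(\lambda_1,\lambda_2)$ put
\[
V=\partial_\tau-2\pi\chi'(\tau)\,(\lambda_1x_1\partial_{x_1}+\lambda_2x_2\partial_{x_2}),\qquad \alpha_j=2\pi\lambda_j\chi'(\tau)\,d\tau .
\]
Put $\alpha_j=0$ on the blocks. Along an orbit crossing the tube, $x_j$ varies monotonically and is multiplied by $e^{-2\pi\lambda_j}$. That is, $\lambda_j$ is added to $s_j$.

\paragraph{The model.} The union of the blocks and tubes is a compact $3$-manifold with corners $W$. It does not depend on $\rho$, while $V$ and the closed forms $\alpha_j$ are affine in $\rho$. Define $\vol=dx_1\wedge dx_2\wedge d\tau$ on tubes and $\vol=(-1)^{j-1}da\wedge db\wedge dc$ on blocks of type $j$. These agree near the faces, so they orient $W$. Direct computation on each piece gives
\begin{equation}\label{eq:model}
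\iota_V\vol=(dx_1+x_1\alpha_1)\wedge(dx_2+x_2\alpha_2).
\end{equation}
The field $V$ vanishes only on the axes of the blocks. Since there are no free ports, the compact set
\[
W_0=\{0\le x_1,x_2\le e^{2\pi}\}
\]
lies in the interior of $W$.

Let $\Sigma$ be the part of the marked input face where $1<s_1<2$ and $0<s_2<1$, with coordinates $\xi=s_1-1$ and $\eta=s_2$.

\begin{lemma}\label{lem:model}
Let $\rho\in(0,1)$ be irrational. Every forward orbit of $V$ starting on $\Sigma$ stays in $W_0$, and the returns to $\Sigma$ satisfy \textup{(R1)--(R3)} with $O=O^\rho$.
\end{lemma}

\begin{proof}
The orbit follows the token from block to block, and converges to an axis if the token gets stuck. By Proposition \ref{prop:network}(a) and monotonicity in the tubes, it stays in $W_0$. Parts (b) and (c) give (R2) and (R3). A return must cross a tube, which takes time $1$, and this gives (R1).
\end{proof}

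\subsection{Polynomial realization}\label{sec:polynomial}

Write $\R^3=\C\times\R$, with $z$ the complex coordinate. Let $\mu\in[0.9,1.1]$ and $\rho=\mu/\sqrt2$, so that $\rho\in(0,1)$. Put $\zeta_1=0$ and $\zeta_2=10$, and define
\[
\gamma(z)=\frac{z}{z-1}+\frac{\mu z^2}{z^2-2},\qquad \theta_j=\operatorname{Im}\big(\gamma(z-\zeta_j)\,dz\big),\qquad \ell_j=\{\zeta_j\}\times\R .
\]
The forms $\theta_j$ are closed, and have three further properties that we need.
\begin{itemize}
\item The residues of $\gamma$ at $1$ and $\sqrt2$ are $1$ and $\rho$. So $\theta_j$ has period $2\pi$ around $\zeta_j+1$ and period $2\pi\rho$ around $\zeta_j+\sqrt2$.
\item Since $\gamma(0)=0$, the form $\theta_j$ vanishes at every point of $\ell_j$.
\item If $q_j=|z-\zeta_j-1|^2\,|(z-\zeta_j)^2-2|^2$, then the coefficients of $q_j\theta_j$ are polynomials over $\Q$ in $\operatorname{Re}z$, $\operatorname{Im}z$ and $\mu$.
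\end{itemize}
Let $P\subset\C$ consist of the six poles $\zeta_j+1$ and $\zeta_j\pm\sqrt2$. Choose a simply connected domain $G\subset\C\setminus P$ containing $\zeta_1$ and $\zeta_2$. Let $H_j$ be the primitive of $\theta_j$ on $G\times\R$ that vanishes on $\ell_j$. Then $H_j=O(|z-\zeta_j|^2)$.

\paragraph{Embedding the model.} Embed each block of type $j$ in $G\times\R$ by an orientation-preserving map
\[
(a,b,c)\longmapsto\big(\zeta_j+\varepsilon(a+ib),\ h\pm\varepsilon c\big).
\]
Choose $\varepsilon$ small and the heights $h$ distinct, so that the images are disjoint and blocks of type $j$ miss $\ell_{3-j}$.

For each wire, choose an arc in $(\C\setminus P)\times\R$ from its output face to its input face. If the label is $\lambda_j=k_j+l_j\rho$, we require that the arc, closed up by a path in $G\times\R$, wind $k_j$ times around $\zeta_j+1$, $l_j$ times around $\zeta_j+\sqrt2$, and zero times around $\zeta_j-\sqrt2$, for $j=1,2$. By general position the arcs can be taken embedded, disjoint from one another and from $\ell_1\cup\ell_2$, and disjoint from the blocks except at their ends.

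The tubes are $1$-handles, $W$ is oriented, and the blocks are embedded compatibly with the orientation. So the embedding extends over the tubes, along thin neighbourhoods of the arcs. We now regard $W$ as a subset of $(\C\setminus P)\times\R$. The embedding is independent of $\mu$, and $W\cap\ell_j$ is the union of the axes of the blocks of type $j$.

Along a tube, from a point $p$ of its first face to a point $p'$ of its last face, we have
\[
\int\theta_j=H_j(p')-H_j(p)+2\pi\lambda_j,\qquad\int\alpha_j=2\pi\lambda_j .
\]
Hence there is a smooth function $F_j$ on $W$, affine in $\mu$, with $dF_j=\alpha_j-\theta_j$ and with $F_j=-H_j$ on every block. Define
\[
u_j^\mu=x_je^{F_j},\qquad\text{and, for any function $u$,}\qquad D_ju=du+u\,\theta_j .
\]
Then $D_ju_j^\mu=e^{F_j}(dx_j+x_j\alpha_j)$. By \eqref{eq:model},
\begin{equation}\label{eq:twisted}
D_1u_1^\mu\wedge D_2u_2^\mu=e^{F_1+F_2}\,\iota_V\vol .
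\end{equation}
Call a pair $(u_1,u_2)$ of smooth functions on $W$ \emph{pinned} if $u_j=1$ and $du_j=0$ at all points of $W\cap\ell_j$, for $j=1,2$. The pair $(u_1^\mu,u_2^\mu)$ is pinned, because $u_j^\mu=(1+ab)e^{-H_j}$ on blocks of type $j$.

The next lemma says that perturbing the pair, while keeping it pinned, has no effect on the orbit structure. Its proof is in Appendix \ref{app:stability}.

\begin{lemma}[Stability]\label{lem:stability}
There is $\varepsilon_0>0$ with the following property. Let $\mu\in[0.9,1.1]$, and let $(\tilde u_1,\tilde u_2)$ be a pinned pair with $\|\tilde u_j-u_j^\mu\|_{C^2(W)}<\varepsilon_0$ for $j=1,2$. Then there are an orientation-preserving smooth embedding $\Phi$ of a neighbourhood of $W_0$ into $W$, and smooth functions $K_j$, such that
\[
\Phi^*(D_j\tilde u_j)=e^{-K_j}D_ju_j^\mu\qquad(j=1,2).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
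Take the network of Proposition \ref{prop:network} and its embedded model $W$. Consider first the functions $u_j^1$, at the parameter $\mu=1$. Since they are pinned, Taylor's formula near $\ell_j$ and a partition of unity give
\[
u_j^1=1+\sum_{i=0}^2\big(\operatorname{Re}(z-\zeta_j)\big)^i\,(\operatorname{Im}z)^{2-i}\,g_{ji},
\]
with $g_{ji}$ smooth on $W$. Extend the $g_{ji}$ smoothly to $\R^3$, and approximate them in $C^2(W)$ by polynomials with rational coefficients. Substituting these in the formula gives a pinned pair of rational polynomials $\tilde u_j$ with $\|\tilde u_j-u_j^1\|_{C^2(W)}<\varepsilon_0/2$. By continuity there is an open interval $J$, with $1\in J\subset[0.9,1.1]$, such that Lemma \ref{lem:stability} applies to this same pair for every $\mu\in J$.

Choose an integer $R$ such that $W$ lies in the open ball of radius $R$. Identifying $1$-forms with vectors, put
\begin{equation}\label{eq:field}
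X_\mu(p)=(R^2-|p|^2)\;(q_1D_1\tilde u_1)\times(q_2D_2\tilde u_2).
\end{equation}
This is polynomial over $\Q$ in $p$ and $\mu$. It vanishes on the sphere of radius $R$, so it defines a flow on the closed ball.

On $W$, the contraction of $X_\mu$ with the Euclidean volume form is a positive multiple of $D_1\tilde u_1\wedge D_2\tilde u_2$. By Lemma \ref{lem:stability} and \eqref{eq:twisted}, the pull-back $\Phi^*X_\mu$ equals $V$ times a smooth positive function near $W_0$. That function is bounded above and away from zero on the compact set $W_0$.

So $\Phi$ carries the forward $V$-orbits of points of $\Sigma$ onto the forward $X_\mu$-orbits of points of $\Phi(\Sigma)$, changing time by a bounded factor. By Lemma \ref{lem:model}, the flow of $X_\mu$ realizes $(\rho,O^\rho)$ on $\Phi(\Sigma)$ whenever $\rho$ is irrational. Rescaling space by $1/R$ finishes the proof.
\end{proof}

\begin{remark}
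We make no claim about orbits that never meet $\Phi(\Sigma)$, and none is needed. Away from the poles, the field \eqref{eq:field} has the two multivalued first integrals $\tilde u_j\exp\int\theta_j$.
\end{remark}

\subsection{An upper bound for the depth}

\begin{proposition}\label{prop:upper}
Suppose that a polynomial vector field, with coefficients computable from $\mu$, defines a flow $\varphi$ on the closed unit ball $D^n\subset\R^n$. Then $\varphi$ has depth at most $\omega_1^\mu$.
\end{proposition}

\begin{proof}
Enumerate the balls with rational centre and positive rational radius. Let $B_i$ and $C_i$ be the intersections of $D^n$ with the $i$-th open ball and the $i$-th closed ball. Define
\[
V_i=\{p\in B_i:\varphi_t(p)\in B_i\text{ for some }t\ge1\},\qquad
\Gamma(S)=\Big\{i: V_i\subset\bigcup_{k\in S}B_k\Big\}.
\]
The map $\Gamma$ is monotone. We check that it is arithmetical.

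The set $V_i$ is open in $D^n$, and rational $t$ suffice in its definition. The flow can be computed from $\mu$ to any precision, uniformly on bounded time intervals. By compactness, the relation $C_m\subset V_i$ is therefore computably enumerable in $\mu$. Now $V_i$ is the union of the sets $C_m$ that it contains. So $i\in\Gamma(S)$ if and only if every $C_m\subset V_i$ is covered by finitely many $B_k$ with $k\in S$. Whether a given finite family covers $C_m$ is decidable, by Tarski's theorem. Thus Theorem \ref{thm:spector} applies to $\Gamma$.

We claim that its stages satisfy
\[
\bigcup_{k\in S_\beta}B_k=D^n\setminus\Omega_\beta(\varphi).
\]
This is clear for $\beta=0$ and is preserved at limits. If it holds for $\beta$, then $i\in S_{\beta+1}$ exactly when $V_i\cap\Omega_\beta(\varphi)=\emptyset$. By the definition of $\mathrm{NW}$, a point lies outside $\Omega_{\beta+1}(\varphi)$ exactly when it belongs to some $B_i$ with this property. This proves the claim, and Theorem \ref{thm:spector} gives the bound.
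\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a standard numbering of the sets of finite sequences that are computably enumerable in $\rho$. Let $T_e^\rho$ consist of the sequences all of whose initial segments lie in the $e$-th set. Let $T^\rho$ be the tree consisting of the empty sequence and all sequences $e\sigma$ with $\sigma\in T_e^\rho$. A single oracle algorithm enumerates $T^\rho$, and hence the rectangles in \eqref{eq:OT} that make up $O_{T^\rho}$. Let $X_\mu$ and $J$ be given by Theorem \ref{thm:realization} for this algorithm.

Let $\mu\in J\setminus\sqrt2\,\Q$, so that $\rho=\mu/\sqrt2$ is irrational. The numbers $\mu$ and $\rho$ are computable from each other. Every tree computable from $\mu$ occurs among the $T_e^\rho$. So for each $\alpha<\omega_1^\mu$, the tree $T^\rho$ has a well-founded node of rank at least $\alpha$. By Proposition \ref{prop:depth} the depth exceeds every such $\alpha$. By Proposition \ref{prop:upper} it is at most $\omega_1^\mu$.
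\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Given a countable $\alpha$, choose an irrational $\rho$ with $\mu=\sqrt2\rho\in J$ whose even-placed binary digits, from some point on, encode a well-ordering of type $\alpha$. Then $\omega_1^\mu>\alpha$, and the degree of $X_\mu$ is bounded independently of $\mu$. This proves the first part. For the second, take $\mu=1$ and use Proposition \ref{prop:upper}.
\end{proof}

\begin{remark}
Every Turing degree contains some $\mu\in J\setminus\sqrt2\,\Q$. By a theorem of Sacks \cite{Sac76}, the ordinals $\omega_1^\mu$ are exactly the countable admissible ordinals greater than $\omega$. So each of these is the exact depth of a member of the family.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:manifolds}]
Let $n=\dim M$, and choose $\mu$ as in the proof of Corollary \ref{cor:main}. The polynomial field $Y=(X_\mu,0)$ on $\R^3\times\R^{n-3}$ leaves the compact set $D\times D^{n-3}$ invariant.

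Embed $M$ analytically in a Euclidean space, which is possible by Morrey's theorem \cite{Mor58}. Orthogonal projection onto a tangent space, followed by a dilation, gives an analytic map $\Psi:M\to\R^n$ that sends an open set $U$ diffeomorphically onto a neighbourhood of $D\times D^{n-3}$. Let $d\Psi^*$ be the adjoint of $d\Psi$ for the induced metric, and let $\operatorname{adj}$ denote the adjugate matrix. Then
\[
Z=d\Psi^*\operatorname{adj}(d\Psi\,d\Psi^*)\,(Y\circ\Psi)
\]
is an analytic vector field on all of $M$, and
\[
d\Psi(Z)=\det(d\Psi\,d\Psi^*)\;Y\circ\Psi .
\]
The determinant is positive on $U$. So on a compact invariant subset of $U$, the flow of $Z$ is a bounded time change of the flow of $Y$ on $D\times D^{n-3}$. It therefore realizes $(\rho,O_{T^\rho})$, with the last $n-3$ coordinates as $w$. Proposition \ref{prop:depth} completes the proof.
\end{proof}

\section{Dynamical mechanisms for depth}

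Three features of the construction account for its exactness, and may be of use elsewhere.

\begin{enumerate}
\item \textbf{Periods do the arithmetic.} The change in a register along a wire is a period of $\theta_j$. It depends only on winding numbers, so approximating $u_j^\mu$ by a polynomial introduces no rounding error.
\item \textbf{Aligned saddles share a threshold.} All comparisons of $s_j$ take place on the single line $\ell_j$. One condition on the $1$-jet of $\tilde u_j$ along this line makes all their thresholds equal. This lets the second half of a circuit undo the first half for every real input.
\item \textbf{An endless computation replaces a cutoff.} The closed set of points that fail to return need not be the zero set of anything. It is enough that its complement can be enumerated from the parameter.
\end{enumerate}

\section{Open Problems}

\paragraph{Prescribing the depth.} We have shown that the depth is unbounded, and that it takes every countable admissible value above $\omega$. To prescribe an arbitrary value one would also have to control the orbits that miss the transversal.

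\begin{problem}
Is every countable ordinal the exact depth of a polynomial flow on $D$? How small can the degree in Corollary \ref{cor:main} be?
\end{problem}

\paragraph{Flows without equilibria, and surface maps.} Our switches rely on curves of equilibria, and our diffeomorphisms are time-one maps in dimension at least three. The method does not address either of the following questions.

\begin{problem}
Is the depth unbounded for nowhere vanishing analytic vector fields on closed three-manifolds? Is it unbounded for analytic diffeomorphisms of closed surfaces?
\end{problem}

\appendix

\section{Proof of the stability lemma}\label{app:stability}

We prove Lemma \ref{lem:stability}. Write $u_j=u_j^\mu$, $v_j=\tilde u_j-u_j$, and $u_{j,r}=u_j+rv_j$ for $0\le r\le1$. Below, `small' means bounded by a quantity that tends to zero with $\varepsilon_0$, uniformly in $r$ and $\mu$. Uniformity holds because all the data depend smoothly on $\mu$ in a compact interval.

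We look for a vector field $Z_r$ on $W$, smooth jointly in $r$ and the point, which is $C^0$-small and satisfies
\begin{equation}\label{eq:moser}
(D_ju_{j,r})(Z_r)=-v_j\qquad(j=1,2).
\end{equation}
These equations are preserved by convex combinations of solutions. So it suffices to solve them on the members of a fixed open cover and use a partition of unity.

\paragraph{Away from the axes.} Outside a fixed neighbourhood of the axes, the forms $D_1u_1$ and $D_2u_2$ are uniformly independent by \eqref{eq:twisted}. The same holds for $D_1u_{1,r}$ and $D_2u_{2,r}$ when $\varepsilon_0$ is small. The solution of \eqref{eq:moser} of least Euclidean norm is then smooth and small.

\paragraph{On a block.} Suppose the block has type $1$; type $2$ is symmetric. Put $f=e^{H_1}v_1$ and $g=e^{H_2}v_2$. Both are $C^2$-small. Since both pairs are pinned, $f$ and $df$ vanish on the axis. Put
\[
x=e^{H_1}u_{1,r}=1+ab+rf,\qquad y=e^{H_2}u_{2,r}=c+rg .
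\]
Then \eqref{eq:moser} reads $dx(Z_r)=-f$ and $dy(Z_r)=-g$.

The partial derivative $y_c$ is close to $1$. The vector fields $E_a=\partial_a-(y_a/y_c)\partial_c$ and $E_b=\partial_b-(y_b/y_c)\partial_c$ annihilate $y$. So
\[
Z_r=-(g/y_c)\,\partial_c+A\,E_a+B\,E_b
\]
solves the second equation for any functions $A$ and $B$. The first equation becomes
\begin{equation}\label{eq:block}
A\,(b+e_1)+B\,(a+e_2)=e_3,
\end{equation}
where
\[
e_1=rf_a-rf_c\,y_a/y_c,\qquad e_2=rf_b-rf_c\,y_b/y_c,\qquad e_3=-f+rf_c\,g/y_c .
\]
Each $e_i$ is $C^1$-small and vanishes on the axis. The block is preserved by $(a,b,c)\mapsto(\nu a,\nu b,c)$ for $0\le\nu\le1$. Hence $e_i=a\,e_i'+b\,e_i''$, where
\[
e_i'=\int_0^1(\partial_ae_i)(\nu a,\nu b,c)\,d\nu,\qquad e_i''=\int_0^1(\partial_be_i)(\nu a,\nu b,c)\,d\nu
\]
are smooth and small. Equation \eqref{eq:block} holds provided that
\[
\begin{pmatrix}e_1'&1+e_2'\\ 1+e_1''&e_2''\end{pmatrix}\begin{pmatrix}A\\B\end{pmatrix}=\begin{pmatrix}e_3'\\e_3''\end{pmatrix}.
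\]
The matrix is close to a permutation matrix, so this system has a smooth and small solution.

\paragraph{Integration.} Since $Z_r$ is small and $W_0$ is compact in the interior of $W$, the flow $\Phi_r$ of $Z_r$ is defined for $0\le r\le1$ on a neighbourhood of $W_0$. Each $\Phi_r$ is an orientation-preserving embedding. By \eqref{eq:moser},
\[
\frac{d}{dr}\,(u_{j,r}\circ\Phi_r)=\big(v_j+du_{j,r}(Z_r)\big)\circ\Phi_r=-\big(u_{j,r}\,\theta_j(Z_r)\big)\circ\Phi_r .
\]
Put $\Phi=\Phi_1$ and $K_j=\int_0^1\theta_j(Z_r)\circ\Phi_r\,dr$. Solving this linear equation gives $\tilde u_j\circ\Phi=e^{-K_j}u_j$. Since $\theta_j$ is closed, Cartan's formula gives $\Phi^*\theta_j=\theta_j+dK_j$. Therefore
\[
\Phi^*(D_j\tilde u_j)=d(e^{-K_j}u_j)+e^{-K_j}u_j\,(\theta_j+dK_j)=e^{-K_j}D_ju_j ,
\]
as required.\qed

\end{document}
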